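\documentclass{article}

\title{On cubes and simplices among the faces of a polytope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amsfonts,amssymb}
\def\R{\mathbb{R}} \def\E{\mathbb{E}} \def\Pr{\mathbb{P}} \def\Ent{{\sf H}}
\def\Lc{{\cal L}} \def\Fc{{\cal F}} \def\rk{\operatorname{rk}}
\def\ex{\operatorname{ex}} \def\Box{\square} \def\leq{\leqslant}
\def\geq{\geqslant} \def\phi{\varphi} \def\eps{\varepsilon}
\def\proof{{\sc Proof. }}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\maketitle

{\small We prove Kalai's cube--simplex conjecture: every convex polytope of
sufficiently high dimension has a face that is an $\ell$-simplex or a
combinatorial $k$-cube. The proof combines the Hard Lefschetz theorem for
polytopes with an entropy estimate for flags and a linear programming
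argument.}

\section*{Introduction}

All polytopes below are convex, and a polytope counts as a face of itself.
A {\em $k$-cube} is any polytope combinatorially equivalent to $[0,1]^k$.

Every 3-polytope has a 2-face with at most five vertices. Kalai \cite{Kalai}
proved that every 5-polytope has a 2-face with at most four vertices, which
answered a question of Perles and Shephard \cite{PS}. Let $f(\ell,k)$ be the
least $d$ such that every polytope of dimension at least $d$ has an
$\ell$-simplex or a $k$-cube among its faces. Thus $f(2,2)=5$. The
{\em cube--simplex conjecture}, stated in \cite{Kalai}, says that $f(\ell,k)$
is always finite.

For simple polytopes, Nikulin \cite{Nik} bounded the average face numbers of
a $k$-face, and Khovanskii \cite{Kh} extended the bound to polytopes simple in
edges. From Nikulin's bound and a theorem of Blind and Blind \cite{BB}, Kalai
deduced the conjecture for simple polytopes and $\ell=2$. De Loera, Fang, Guo,
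Lu and Zheng \cite{DFGLZ} recently proved it for simple polytopes and all
$\ell$. For general polytopes the known results concern faces of dimension at
most three. Meisinger, Kleinschmidt and Kalai \cite{MKK} showed that every
rational 9-polytope has a 3-face from a certain finite list. By \cite{DFGLZ},
every 15-polytope has a 3-face with at most 13 facets.

We will prove the conjecture in full: {\em $f(\ell,k)$ is finite for all
$\ell$ and $k$} (theorem \ref{main}). In particular, every polytope of
sufficiently high dimension has a $k$-face with at most $2^k$ vertices. It also
has a $k$-simplex as a quotient, as Perles conjectured (see \cite{Kalai,MKK}).
Furthermore, if there are polytopes of arbitrarily high dimension whose
$k$-faces are all equivalent to a given polytope $Q$, then $Q$ is a simplex or
a cube. Our bound on $f(\ell,k)$ is effective but very large. The lower bounds
in \cite{DFGLZ} have order $\ell k$.

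The argument runs as follows. In section 1 we compare face numbers by means of
Karu's Hard Lefschetz theorem. This is the only deep result we use. In section
2 we find a large face whose number of facets is linear in its dimension. In
section 3 we show that such a polytope has a large face whose vertices lie in
two disjoint proper faces. In section 4 we iterate this statement and obtain a
cube or a simplex.

\section{Face numbers and the Hard Lefschetz theorem}

Let $P$ be a $d$-polytope in $V=\R^d$, and let $f_k$ be the number of its
$k$-faces, so that $f_d=1$. For a nonempty face $F$ let $V_F\subset V$ be the
linear subspace parallel to $F$. Put $R={\rm Sym}(V)$, with $V$ in degree 1,
and $R_F=R/(V_F)$. The ring $R_F$ consists of the polynomial functions on the
normal cone of $F$.

\paragraph{Intersection cohomology.} We need the following facts on the
minimal extension sheaf of the normal fan of $P$. For the first two see
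\cite{BBFK,BL}. The third is due to Karu \cite{Karu}.
\begin{itemize}
\item There are graded free $R_F$-modules $\Lc_F$ and compatible $R$-linear
restriction maps $\Lc_F\to\Lc_{F'}$ for $F\subset F'$. Each $\Lc_F$ vanishes in
negative degrees. Its degree zero part is spanned by an element $1\ne0$, and
the restriction maps take $1$ to $1$.
\item The cellular complex $C^\bullet$, with $C^k=\bigoplus_{\dim F=k}\Lc_F$
and the signed restriction maps as the differential, has cohomology only at
$k=0$. Put $IH=H^0(C^\bullet)/V\cdot H^0(C^\bullet)$.
\item Let $\lambda$ act on each $\Lc_F$ as multiplication by a point of $F$,
that is, by the support function of $P$. Then $\lambda^{d-2k}:IH^k\to IH^{d-k}$
is an isomorphism for $k\leq d/2$.
\end{itemize}

\begin{theorem}
\label{upper}
For every $d$-polytope and $0\leq j\leq d$ we have
$$f_j\leq\binom{d+1}{j+1}\max_{p\geq d/2}f_p.$$
\end{theorem}

\proof Let $A^\bullet\subset C^\bullet$ be the subcomplex with
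$A^k=\bigoplus R_F\cdot1$. Choose a generic basis $\theta_1,\dots,\theta_d$ of
$V$. Let $K_s$ be the Koszul complex of $\theta_1,\dots,\theta_s$ over $R$,
placed in cohomological degrees $-s,\dots,0$. If $\dim F=k\geq d-s$, then
$$H^{-q}(K_s\otimes R_F)=\Lambda^q\bigl(V_F\cap\langle\theta_1,\dots,
\theta_s\rangle\bigr),\eqno(1)$$
and this space lies in internal degree $q$. The intersection in (1) has
dimension $k+s-d$.

Put $W=H^0(K_d\otimes A^\bullet)$. By (1), its component of internal degree $k$
satisfies $\dim W_k\leq f_k$. (In fact $W_k$ is the space of Minkowski weights
on the $k$-faces, cf.\ \cite{FS}.) Formula (1) also shows that
$H^{-1}(K_d\otimes D^\bullet)=0$ whenever each $D^k$ is a sum of free
$R_F$-modules with $\dim F=k$. The complex $C^\bullet/A^\bullet$ is of this
kind, because $1$ belongs to a basis of $\Lc_F$. So $W$ embeds in
$H^0(K_d\otimes C^\bullet)=IH$, compatibly with $\lambda$. Hence
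$\dim W_k\leq\dim W_{d-k}$ for $k\leq d/2$, and all $W_k$ have dimension at most
$\mu=\max_{p\geq d/2}f_p$.

Fix $j$, and let $A'\subset A^\bullet$ consist of the terms $A^k$ with
$k\geq j$. For $d-j\leq s\leq d$ and $k\geq j$, let $b(s,k)$ be the dimension of
$H^{d-s}(K_s\otimes A')$ in internal degree $k+s-d$. By (1) we have $b(s,k)=0$
for $k>d$. The vanishing statement above, applied to $A^\bullet/A'$, embeds
$H^0(K_d\otimes A')$ in $W$. So $b(d,k)\leq\mu$. With $q=k+s-d$, the exact
sequence
$$H^{d-s-1}(K_{s+1}\otimes A')_{q+1}\to H^{d-s}(K_s\otimes A')_q
\xrightarrow{\theta_{s+1}}H^{d-s}(K_s\otimes A')_{q+1}$$
gives $b(s,k)\leq b(s+1,k)+b(s,k+1)$. By descending induction,
$b(s,k)\leq\binom{2d-s-k}{d-s}\mu$ for $k\leq d$.

Now $b(d-j,j)$ is the dimension $z_j$ of the space of cellular $j$-cocycles of
$P$. Thus $z_j\leq\binom dj\mu$. Since $P$ is acyclic, $f_j=z_j+z_{j+1}$.
$\Box$

\paragraph{Flags and chains.} The {\em rank} of a face is $\rk F=\dim F+1$.
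Every interval $[A,B]$ of a face lattice is the face lattice of a polytope of
rank $\rk B-\rk A$. A {\em flag} is a maximal chain, and $\phi[A,B]$ or
$\phi(P)$ denotes the number of flags. A polytope of rank $n$ has at least $n!$
flags. Define its {\em excess} by
$$\ex(P)=\log\bigl(\phi(P)/n!\bigr)\geq0.$$
Let $\alpha=(\alpha_1,\dots,\alpha_r)$ be a composition of $n$, with zero parts
allowed. We write $f_\alpha$ for the number of chains
$\varnothing=G_0\subseteq G_1\subseteq\dots\subseteq G_r=P$ such that
$\rk G_i-\rk G_{i-1}=\alpha_i$.

Suppose that $s=\alpha_i+\alpha_{i+1}>0$. Apply theorem \ref{upper} to all the
intervals $[G_{i-1},G_{i+1}]$ and sum. We find that for some $b>s/2$ the
replacement of $(\alpha_i,\alpha_{i+1})$ by $(b,s-b)$ decreases $f_\alpha$ by a
factor of at most $s2^s\leq4^n$. Call this replacement a {\em move at $i$}. It
increases one partial sum of $\alpha$ by more than $(\alpha_{i+1}-\alpha_i)/2$
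and does not change the others.

\begin{proposition}
\label{rough}
A polytope $P$ of rank $n\geq1$ has a face $G$ of rank $k\geq\sqrt n$ with
$\ex(G)\leq2k^6$.
\end{proposition}

\proof Start from $\alpha=(1,\dots,1)$ and make a move at $i$ whenever
$\alpha_{i+1}\geq\max(\alpha_i,1)$. After at most $n^2$ moves the parts decrease
strictly until they reach zero. So $\alpha_1\geq\sqrt n$, and
$f_\alpha\geq4^{-n^3}\phi(P)$. Some face $G$ of rank $\alpha_1$ has
$\phi(G)\leq\phi(P)/f_\alpha\leq4^{n^3}$. $\Box$

\begin{proposition}
\label{transport}
Let $P$ have rank $n\geq1$, and let $\log f_\alpha\geq\ex(P)-x$ for a
composition $\alpha$ with $r$ parts. Then $P$ has a face $G$ with
$\rk G\geq n/(2r)$ and $\ex(G)\leq x+4r^3n$.
\end{proposition}

\proof Make a move at $i$ whenever $\alpha_{i+1}\geq\alpha_i+n/r^2$. This stops
after at most $2r^3$ moves. The final composition satisfies
$n\leq r\alpha_1+n/2$ and $\log f_\alpha\geq\ex(P)-x-3r^3n$. Let $G$ be a face
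of rank $\alpha_1$ with the fewest flags. Then
$\phi(P)\geq f_\alpha\,\phi(G)\,\alpha_2!\cdots\alpha_r!$, whence
$\ex(G)\leq\ex(P)-\log f_\alpha+n\log r$. $\Box$

\section{Faces with few facets}

To use proposition \ref{transport} we need many chains of small length. Most
of this section is devoted to the following statement. The constants in
$O(\cdot)$ are absolute.

\begin{proposition}
\label{short}
Let $\Lambda$ exceed a suitable absolute constant. Let $Q$ be a polytope of
rank $n\geq1$ with $\ex(Q)\leq\Lambda n$. Then there are a face $A$ of rank at
most $n/2$ and a composition $\alpha$ with $O(\log\Lambda)$ parts such that
$$\log f_\alpha[A,Q]\geq\ex[A,Q]-O\bigl(n\sqrt\Lambda\log\Lambda\bigr).$$
\end{proposition}

\paragraph{Flips and atoms.} We view an interval $[A,B]$ of rank $L$ as the
face lattice of a pointed cone in $\R^L$. Its atoms are the extreme rays, and
$\vee$ denotes the join of faces. Let $\Phi=(F_0,\dots,F_L)$ be a flag of
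$[A,B]$. For $0<t<L$ the {\em flip at $t$} replaces $F_t$ by the other face
strictly between $F_{t-1}$ and $F_{t+1}$. Each flip is a bijection on flags.

For $1\leq t\leq L$, flip successively at $t-1,t-2,\dots,1$, and let $a_t$ be
the atom of the resulting flag. None of the new faces lies in $F_{t-1}$, so
$F_t=F_{t-1}\vee a_t$. Hence the rays $a_1,\dots,a_L$ are linearly independent.
Dually, flipping at $t,t+1,\dots,L-1$ gives a facet $K_t$, and the linear forms
of $K_1,\dots,K_L$ are independent. If $\Phi$ is uniformly random, then each
$a_t$ is distributed as $F_1$, and each $K_t$ as $F_{L-1}$.

The next lemma is an iterated form of Radon's theorem. A similar use of
circuits appears in \cite{NP}.

\begin{lemma}
\label{radon}
Let $\cal A$ be a set of atoms of $[A,B]$. There is a face $E\in[A,B]$ which is
the join of at most $\frac23(\rk E-\rk A)$ elements of $\cal A$, and such that
the faces $a\vee E\ne E$, $a\in\cal A$, take at most $L$ different values.
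\end{lemma}

\proof The face $A$ has the first property. Take a maximal face $E$ with this
property. In the cone of $[E,B]$, the atoms $a\in\cal A$ outside $E$ project to
rays, and $a\vee E$ depends only on the ray. It suffices to show that the
distinct rays are linearly independent.

Suppose that $c$ of them form a minimal dependent set. The cone is pointed, so
$c\geq3$ and the dependence has coefficients of both signs. One sign occurs at
most $\lfloor c/2\rfloor\leq\frac23(c-1)$ times. The smallest face containing
the rays of this sign contains all $c$ rays, so its rank over $E$ is at least
$c-1$. This contradicts the maximality of $E$. $\Box$

\paragraph{A random chain.} Fix $Q$, $n$ and $\Lambda$ as in proposition
\ref{short}. Put $\beta=\sqrt\Lambda$ and $s_i=6\Lambda\,(10/11)^i$. Let
$r=O(\log\Lambda)$ be the least index with $s_r\leq\beta$. For faces
$A\subseteq B$ put
$$\omega(A,B)=\frac{\phi[A,B]}{n^{\rk B-\rk A}},\qquad\psi(A)=\omega(A,Q).$$
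Then $e^{-n}\leq\psi\leq e^{\Lambda n}$. Let $u_{r+1}=\psi$, and let $w_{r+1}$ be
the indicator function of the face $Q$. For $i=r,\dots,0$ define
$$w_i(B)=u_{i+1}(B)^{1-1/\beta}e^{-s_i\rk B/\beta},\qquad
u_i(A)=\sum_{B\supseteq A}\omega(A,B)w_i(B).$$
The second formula holds for $i=r+1$ as well. It implies that for any fixed $k$
$$\sum_{B\supseteq A,\ \rk B=k}\omega(A,B)u_i(B)\leq u_i(A).\eqno(2)$$
We have $\psi(A)\leq\sum_B\omega(A,B)\psi(B)\leq(n+1)\psi(A)$. So the passage
from $u_{i+1}$ to $u_i$ increases $\max|\log(u/\psi)|$ by at most
$\beta n+6\beta n+\log(n+1)$. Therefore
$$|\log(u_i/\psi)|\leq\delta,\quad\mbox{where }\delta=8(r+1)\beta n.\eqno(3)$$
We take $\Lambda$ so large that $n+2\delta\leq\Lambda n$.

Define a Markov chain $\varnothing=B_{-1}\subseteq B_0\subseteq\dots\subseteq
B_{r+1}=Q$ by
$$\Pr(B_i=B\mid B_{i-1}=A)=\omega(A,B)w_i(B)/u_i(A).$$
Given the chain, choose independent uniform flags $\Phi_i$ of
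$[B_{i-1},B_i]$ for $1\leq i\leq r+1$.

Since $u_0(\varnothing)\geq u_1(\varnothing)^{1-1/\beta}$, formulas (2) and (3)
give for $k>n/2$
$$\Pr(\rk B_0=k)\leq\left(\frac{u_1(\varnothing)}{\min u_1}\,e^{-s_0k}
\right)^{1/\beta}\leq e^{-n}.$$
Consequently
$$\Pr(\rk B_0\leq n/2)\geq1/2.\eqno(4)$$

\paragraph{One interval of the chain.} Fix $i$ with $1\leq i\leq r+1$. Write
$A=B_{i-1}$, $B=B_i$, $\Phi=\Phi_i=(F_0,\dots,F_L)$, $u=u_i$, $w=w_i$ and
$s=s_i$. Note that $s_{i-1}=1.1s$. For an atom $a$ of $[A,Q]$ let
$$p(a)=\Pr(F_1=a\mid A)=\frac{u(a)}{n\,u(A)},\qquad
p_B(a)=\Pr(F_1=a\mid A,B).$$
Define $X(a)$, $Z(a)$ and, if $i\leq r$ and $C\in[A,B]$, also $Y(C)$ by
$$\log\frac1{p(a)}=\log n+1.1s+X(a),\qquad
\log\frac1{p_B(a)}=\log n+0.1s+Z(a),$$
$$Y(C)=\log\frac{w(B)}{w(C)}+s(\rk B-\rk C).$$
If $L$ is too small for a face such as $F_1$ or $F_{L-j}$ to exist, we set the
corresponding variable equal to $-\infty$. We write $x_+=\max(x,0)$.

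\begin{lemma}
\label{tails}
We have $\E\,X(F_1)_+\leq\beta$. If $i\leq r$, then also
$\E\,e^{Y(F_{L-j})/(\beta-1)}\leq1$ for each fixed $j\geq0$, and
$\E\,Z(F_1)_+\leq3\beta$.
\end{lemma}

\proof By the definitions,
$w_{i-1}(A)\,p(a)\,e^{X(a)/\beta}=w_{i-1}(a)/n$. Hence
$$\E\bigl(e^{X(F_1)/\beta}\mid B_{i-2}\bigr)=\sum_{a\supsetneq B_{i-2}}
\frac{\omega(B_{i-2},a)w_{i-1}(a)}{u_{i-1}(B_{i-2})}\leq1.$$
The first claim follows, since $x_+\leq\beta e^{x/\beta}$.

Let $i\leq r$. Given $A$, put $\nu(C)=\omega(A,C)w(C)/u(A)$. This is a
probability distribution on $[A,Q]$. The conditional probability of a pair
$(F_{L-j},B)=(C,B)$ is $\omega(A,C)\omega(C,B)w(B)/u(A)$. Its product with
$e^{Y(C)/(\beta-1)}$ equals
$$\nu(C)\,\omega(C,B)\,u_{i+1}(B)/u_{i+1}(C).$$
Summing over $B$ by (2), and then over $C$, we get the second claim.

Now let $L\geq1$. Given $A$ and $B$, take the atoms $a_t$ of one uniform flag
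and the facets $K_t$ of an independent one. The matrix of values of the forms
on the rays is nonsingular. So there is a permutation $\pi$ with
$a_t\not\subset K_{\pi(t)}$ for all $t$. Choose $t$ uniformly and put
$(a,K)=(a_t,K_{\pi(t)})$. Then $a$ and $K$ are distributed as $F_1$ and
$F_{L-1}$, and their joint distribution is at most $L$ times the product of
the marginals. Since $B=a\vee K$ and $L\leq n$, it follows that
$$\Pr(a,K\mid A)\leq\nu(K)\,p_B(a)\,w(B)/w(K).$$
So the variable $T=\log\frac{p(a)w(K)}{p_B(a)w(B)}$ satisfies
$\E(e^T\mid A)\leq\sum\nu(K)p(a)\leq1$. But $Z(a)=T+X(a)+Y(K)$, and the positive
part of each summand has mean at most $\beta$. $\Box$

Let $\Ent$ denote the Shannon entropy. We will use Gibbs' inequality:
$\Ent(\xi\mid\eta)\leq\E\log(1/q(\xi\mid\eta))$ for any nonnegative weights $q$
with $\sum_xq(x\mid\eta)\leq1$.

\begin{lemma}
\label{window}
There is a face $C=C_i\in[A,B]$, depending on $\Phi$, such that
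$$\Ent(\Phi\mid A,C,B)\leq\E L\cdot\log n+24\beta n.$$
\end{lemma}

\proof The flag $\Phi$ is determined by $a_1,\dots,a_L$. By lemma \ref{tails},
$$\E\sum_tX(a_t)_+\leq\beta n,\quad\mbox{and}\quad
\E\sum_tZ(a_t)_+\leq3\beta n\ \mbox{ if }i\leq r.\eqno(5)$$
If $i=r+1$, then $1.1s\leq\beta$. In this case take $C=A$ and apply Gibbs'
inequality with the weights $\prod p(a_t)$. From now on let $i\leq r$.

Call an atom $a$ of $[A,Q]$ {\em cheap} if $X(a)\leq0.1s$. There are at most
$M=ne^{1.2s}$ cheap atoms. Apply lemma \ref{radon} to those lying in $B$. We get
a face $E$ that depends only on $A$ and $B$. Call the $t$-th step of a flag
{\em idle} if $F_t\vee E=F_{t-1}\vee E$. Let $S$ be the set of idle steps of
$\Phi$, and put $j=|S|$. Then $j\geq\rk E-\rk A$.

Suppose that step $t$ is idle and step $t+1$ is not. Let the flip at $t$ replace
$F_t$ by $F'$. From $F'\vee F_t=F_{t+1}$ we get $F'\vee E=F_{t+1}\vee E$. So the
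idle step has moved up by one place, and the set of joins with $E$ has not
changed. Moreover, if $F_t=F_{t-1}\vee a$, then $F_{t+1}=F'\vee a$.

Repeat such flips until the idle steps are the last $j$ steps. We get a flag
$\Phi^*=(F^*_0,\dots,F^*_L)$. The flag $\Phi$ can be recovered from $\Phi^*$ and
$S$, so the map $\Phi\mapsto\Phi^*$ is at most $2^n$-to-one. Put $C=F^*_{L-j}$.
Let $\Phi^-$ and $\Phi^+$ be the parts of $\Phi^*$ in $[A,C]$ and $[C,B]$.

{\em The upper part.} The flag $\Phi^+$ is obtained from $C$ by joining the
atoms $a_t$, $t\in S$, one after another. The weights $\prod_{t\in S}p_B(a_t)$
and (5) give
$$\Ent(\Phi^+\mid A,C,B)\leq\E j\cdot(\log n+0.1s)+3\beta n.\eqno(6)$$
Further, $B=C\vee E$ is the join of $C$ and at most $\frac23j$ cheap atoms. Give
each set of $k$ cheap atoms the weight $e^{-n}(n/M)^k$. These weights sum to at
most 1, and so
$$\Ent(B\mid A,C)\leq0.8s\,\E j+n.\eqno(7)$$
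On the other hand,
$$\Pr(\Phi^+\mid A)\leq2^n\phi[A,C]\,n^{-L}\frac{w(B)}{u(A)}
=2^n\nu(C)\,n^{-j}e^{Y(C)-sj}.$$
By lemma \ref{tails} we have $\E\,e^{Y(C)/(\beta-1)}\leq2^n(n+1)\leq4^n$. By
Jensen's inequality $\E\,Y(C)\leq2\beta n$. Since
$\Ent(C\mid A)\leq\E\log(1/\nu(C))$, we obtain
$$\Ent(\Phi^+\mid A,C)\geq\E j\cdot(\log n+s)-3\beta n.$$
Comparison with the sum of (6) and (7) shows that $0.1s\,\E j\leq7\beta n$. So
the right side of (6) is at most $\E j\cdot\log n+10\beta n$.

{\em The lower part.} The steps of $\Phi^-$ are not idle, so
$F^*_{h-1}=F^*_h\cap(F^*_{h-1}\vee E)$ for $h\leq L-j$. Thus $\Phi^-$ is
determined by $C$ and the chain of joins with $E$. This chain is determined by
the sequence of faces $a_t\vee E$, $t\notin S$. Give the weight $1/(2n)$ to each
of the at most $n$ faces $a\vee E\ne E$ with $a\subset B$ cheap. For every atom
$a$, add $p(a)/2$ to the weight of $a\vee E$. If $a$ is not cheap, then
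$1.1s+X(a)\leq12X(a)$. So every face $a_t\vee E$, $t\notin S$, has weight at
least $e^{-12X(a_t)_+}/(2n)$. By (5),
$$\Ent(\Phi^-\mid A,C,B)\leq\E(L-j)\cdot\log n+n+12\beta n.$$
It remains to add the two bounds and $\Ent(S\mid A,C,B)\leq n$. $\Box$

\medskip
{\sc Proof of proposition \ref{short}.} Given $B_0$, the probability of a
sequence $\Phi_1,\dots,\Phi_{r+1}$ equals
$$\frac{n^{\rk B_0-n}}{u_1(B_0)}\prod_{i=1}^r\frac{w_i(B_i)}{u_{i+1}(B_i)}
\leq\frac{n^{\rk B_0-n}}{\psi(B_0)}\,e^{2\delta}.$$
Here we used (3) and $w_i/u_{i+1}\leq u_{i+1}^{-1/\beta}\leq e^{\beta n}$. This
bounds the conditional entropy of the sequence from below.

Let $\chi(A)$ be the number of weakly increasing chains of $2r$ faces in
$[A,Q]$. The chain $C_1,B_1,\dots,C_r,B_r$ has conditional entropy at most
$\E\log\chi(B_0)$. Together with lemma \ref{window} this bounds the same entropy
from above. The terms with $\log n$ cancel, and we are left with
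$$\E\log\frac{\psi(B_0)}{\chi(B_0)}\leq2\delta+24(r+1)\beta n=O(r\beta n).$$
Since $f_\alpha\leq\phi/\prod\alpha_i!$, we always have
$\chi(A)\leq(2r+1)^ne^n\psi(A)$. So the logarithm above is at least $-O(rn)$.
By (4) it is $O(r\beta n)$ for some value $A$ of $B_0$ with $\rk A\leq n/2$.
Finally, $\log\psi(A)\geq\ex[A,Q]-n$, and $\chi(A)$ is a sum of at most
$(n+1)^{2r}$ numbers $f_\alpha[A,Q]$, where $\alpha$ has $2r+1$ parts. $\Box$

\begin{theorem}
\label{few}
There is an absolute constant $c_0$ such that every polytope of rank $n\geq1$
has a face $G$ of rank at least $n^{1/4}/4$ with at most $c_0\rk G$ facets.
\end{theorem}

\proof Let $G$ be a polytope of rank $k$ with $\ex(G)\leq\Lambda k$. Apply
proposition \ref{short} to its dual. The resulting interval is dual to a face
of $G$ of rank at least $k/2$. Apply proposition \ref{transport} to this face.
We get a face $G'$ with $k/\rk G'=O(\log\Lambda)$ and
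$\ex(G')=O(k\sqrt\Lambda\log\Lambda)$. If $\Lambda$ exceeds an absolute constant
$\Lambda_0$, this gives
$$\rk G'\geq k\Lambda^{-1/100},\qquad\ex(G')\leq\Lambda^{2/3}\rk G'.$$
Start from the face of proposition \ref{rough}, with $\Lambda=2k^5$, and
iterate. In total the rank drops by a factor of at most
$\Lambda^{3/100}\leq2\sqrt k$. We reach a face $G_1$ of rank at least
$n^{1/4}/2$ with $\ex(G_1)\leq\Lambda_0\rk G_1$.

Among the faces of $G_1$ choose $G$ minimizing $\ex(G)-2\Lambda_0\rk G$. Then
$\rk G\geq\frac12\rk G_1$. Each facet $H$ of $G$ has
$\ex(H)\geq\ex(G)-2\Lambda_0$. Since $\phi(G)=\sum_H\phi(H)$, there are at most
$e^{2\Lambda_0}\rk G$ facets. $\Box$

\section{Cayley faces}

A polytope is called a {\em Cayley polytope} if all its vertices lie in the
union of two disjoint proper faces. Pyramids and prisms are examples. We will
show that large Cayley faces cannot be avoided.

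\paragraph{Faces on the two sides of a hyperplane.} The first lemma is close to
the results of \cite{BBC} on faces missed by a hyperplane.

\begin{lemma}
\label{updown}
Let $v$ be a vertex of a $d$-polytope and $g$ an affine function. There are
faces $F^-$ and $F^+$ containing $v$ such that $g<g(v)$ on $F^-\setminus\{v\}$,
$g\geq g(v)$ on $F^+$, and $\dim F^-+\dim F^+\geq d$.
\end{lemma}

\proof We use induction on $d$, the case $d=0$ being clear. Realize the vertex
figure at $v$ as a hyperplane section $Q$. Add to $g-g(v)$ a small generic
positive affine function. We get a function $h$ with distinct nonzero values at
the vertices of $Q$. It is negative at the same vertices as $g-g(v)$. We need a
negative face and a positive face of $Q$, possibly empty, whose ranks add up to
at least $d$.

Let $a$ be the largest rank of a negative face. We may assume that $a<d$. Among
the faces of rank $a+1$ take one on which the maximum of $h$ is smallest. Let
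this maximum be attained at $w$. Then $h(w)>0$. Apply the induction hypothesis
to $Q$, $w$ and $h$. The lower face has dimension at most $a$, for otherwise it
would have a face of rank $a+1$ avoiding $w$. So the upper face is positive and
has rank at least $d-a$. $\Box$

\begin{lemma}
\label{avoid}
Suppose that no face of $G$ of dimension greater than $m$ is a pyramid. Then
every proper face $T$ of $G$ is disjoint from some nonempty face of codimension
at most $m$.
\end{lemma}

\proof Take an affine function $g\geq0$ on $G$ that vanishes exactly on $T$.
Among the vertices outside $T$, let $v$ minimize $g$. In lemma \ref{updown}, all
other vertices of $F^-$ lie in $T$. So $F^-$ is a point or a pyramid, and $F^+$
is the required face. $\Box$

\begin{lemma}
\label{key}
Let $G$ be a $d$-polytope with no Cayley face of dimension greater than $m$.
Let $H$ be a facet, $A$ a nonempty set of its vertices, and $Y_1,\dots,Y_b$
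faces disjoint from $H$. Suppose that every face of codimension at most $m$
meets $A$ or lies in some $Y_i$. Then $d<|A|+m(b+1)$.
\end{lemma}

\proof Let $U$ be the set of vertices outside $H$. By lemma \ref{avoid}, it
contains at least $d-m+1$ affinely independent points. The affine functions $g$
with $g\geq0$ on $U$ and $g=-1$ on $A$ form a nonempty polyhedron. Take $g$ in
a minimal face of this polyhedron, and let $Z=\{v\in U:g(v)=0\}$. By
minimality, an affine function vanishing on $Z\cup A$ vanishes on $U$. So $Z$
contains at least $d-m+1-|A|$ affinely independent points.

Apply lemma \ref{updown} at a vertex $v\in Z$. The other vertices of $F^-$ have
$g<0$, so they lie in $H$. Hence $\dim F^-\leq m$. The face $F^+$ then has
codimension at most $m$ and misses $A$. Therefore $v$ lies in some $Y_i$.

Since $g\geq0$ on $Y_i$, the set $F_i=Y_i\cap\{g=0\}$ is a face. Suppose it is
not empty. As $g$ is negative somewhere on $G$, there is a face $F'$ having
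$F_i$ as a facet, with $g<0$ on $F'\setminus F_i$. The vertices of $F'$ lie in
the disjoint faces $F_i$ and $F'\cap H$. So $\rk F_i=\dim F'\leq m$. The faces
$F_i$ cover $Z$, whence $d-m+1-|A|\leq mb$. $\Box$

\paragraph{Stable faces.} We now look for a face to which lemma \ref{key}
applies with small $A$ and $b$. Recall that a {\em sunflower} is a family of
sets whose pairwise intersections all equal one set, the {\em kernel}. Removing
the kernel from the members leaves the {\em petals}. Any family of more than
$j!D^j$ sets of size $j$ contains a sunflower with $D+1$ members \cite{ER}. Our
use of sunflowers resembles the plucking procedure of Razborov \cite{Raz}.

Fix $m\geq1$, and put $J=m+1$ and $c=4c_0$. Starting from $q_1=m$ and
$\lambda_1=1$, define successively for $j=2,\dots,J$
$$D_j=\left\lceil\frac{4cq_{j-1}}{\lambda_{j-1}}\right\rceil+1,\qquad
\Delta_j=j!D_j^j,\qquad\lambda_j=\frac{\lambda_{j-1}}{4J\Delta_j},$$
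$$E_j=j!\left\lceil\frac{4c(q_{j-1}+m)}{\lambda_j}\right\rceil^j,\qquad
q_j=2cjq_{j-1}+J^2E_j.$$
These numbers depend only on $m$, and
$$\sum_{j>i}\Delta_j\lambda_j\leq\frac{\lambda_i}{2J}.\eqno(8)$$

For a set $\sigma$ of facets of a polytope $G$, let $G_\sigma$ be their
intersection, with $G_\varnothing=G$. Consider a family $\Fc$ of sets $\sigma$
with $2\leq|\sigma|\leq J$ and $G_\sigma=\varnothing$. A nonempty set is called
{\em $j$-full} if it is the kernel of a sunflower formed by $D_j$ members of
$\Fc$ of size $j$. We say that $\Fc$ is {\em admissible} if
\begin{itemize}
\item no member contains another one,
\item no member of size greater than $j$ contains a $j$-full set,
\item no $D_j+1$ members of size $j$ form a sunflower with nonempty kernel.
\end{itemize}
A subfamily of an admissible family is admissible. Give a member $\sigma$ the
weight $\lambda_{|\sigma|}$, and let $\lambda(\Fc)$ be the total weight. A facet
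belongs to at most $\Delta_j$ members of size $j$. By (8), the members
containing a given facet have total weight at most $1/2$.

Call a set $\sigma$ {\em free} if it contains no member of $\Fc$ and no $j$-full
set with $j\leq|\sigma|$. Let $\sigma$ be free, with $2\leq|\sigma|\leq J$ and
$G_\sigma=\varnothing$. Delete from $\Fc$ all members of larger size that meet
$\sigma$, and then add $\sigma$. Every new full set lies in $\sigma$, so the
family remains admissible. By (8), its weight grows by at least
$\lambda_{|\sigma|}/2$. Free sets disjoint from $\sigma$ remain free.

Let $N(G)$ be the number of nonempty facets of $G$. Let $G_0$ be a polytope with
$N(G_0)\leq c_0\rk G_0$. Among the pairs consisting of a nonempty face $G$ of
$G_0$ and an admissible family $\Fc$ on $G$, choose one that minimizes
$$N(G)+\log f_0(G)-\lambda(\Fc)-c\,\rk G.$$
We call $G$ a {\em stable face}. The minimized quantity is at least
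$N(G)/2-c\,\rk G$. For the pair $(G_0,\varnothing)$ it is at most
$-2c_0\rk G_0$, because $f_0\leq2^N$. Hence
$$\rk G\geq\tfrac12\rk G_0,\qquad N(G)\leq2c\,\rk G.\eqno(9)$$
In the next three lemmas $G$ is stable and $\dim G\geq q_J$.

\begin{lemma}
\label{stable}
Let $Y$ be a nonempty face of $G$ of codimension $q$. Then $Y$ lies in at most
$2cq$ facets, and $f_0(Y)\geq e^{-cq}f_0(G)$. For $j\leq J$, a collection of
pairwise disjoint free sets $\sigma$ with $|\sigma|\leq j$ and
$Y\cap G_\sigma=\varnothing$ has at most $4cq/\lambda_j$ elements.
\end{lemma}

\proof For each facet of $Y$ choose one facet of $G$ that cuts it out, and
identify the two. Call the other $l=N(G)-N(Y)$ facets of $G$ {\em lost}. They
include the facets that contain $Y$ or miss $Y$. The members of $\Fc$ without
lost elements form an admissible family on $Y$, of weight at least
$\lambda(\Fc)-l/2$.

Suppose that $t$ sets of the given collection have no lost elements. They have
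size at least 2, and we can add them to this family one by one. By the choice
of $(G,\Fc)$,
$$\frac l2+\log\frac{f_0(G)}{f_0(Y)}+\frac{t\lambda_j}2\leq cq.$$
All three terms are nonnegative, and the collection has at most $l+t$ elements.
$\Box$

Call a set $\sigma$ of at most $J$ facets {\em good} if, for every nonempty
$\tau\subseteq\sigma$, the face $G_\tau$ is nonempty and has codimension at most
$q_{|\tau|}$. Call $\sigma$ {\em critical} if it is not good but all its proper
subsets are. A critical set has at least two elements.

\begin{lemma}
\label{free}
If $|\sigma|\leq J$, $G_\sigma\ne\varnothing$, and all proper subsets of
$\sigma$ are good, then $\sigma$ is free.
\end{lemma}

\proof Clearly $\sigma$ contains no member of $\Fc$. A $j$-full set has fewer
than $j$ elements, so it suffices to show that no good set $\tau$ is $j$-full.
Otherwise consider the $D_j$ petals of the corresponding sunflower. They have
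size at most $j-1$, and they are free because $\Fc$ is admissible. Lemma
\ref{stable} with $Y=G_\tau$ gives $D_j\leq4cq_{j-1}/\lambda_{j-1}$, which is
false. $\Box$

\begin{lemma}
\label{critical}
Some facet $H$ of $G$ belongs to at most $E_2+\dots+E_J$ critical sets, and
each of these sets has empty intersection.
\end{lemma}

\proof Suppose that a facet belongs to more than $E_j$ critical sets of size $j$
with empty intersection. Some of them form a sunflower with more than
$4cq_{j-1}/\lambda_j$ members and nonempty kernel $\kappa$. The kernel and the
petals are good. By lemma \ref{free} the petals are free, and this contradicts
lemma \ref{stable} with $Y=G_\kappa$.

It remains to find a facet that belongs to no critical set $\sigma$ with
$G_\sigma\ne\varnothing$. Let $\sigma$ be such a set of size $j$. Call a facet a
{\em witness} of $\sigma$ if it contains $G_\sigma$ but contains no $G_\tau$ with
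$\tau\subsetneq\sigma$. The face $G_\sigma$ lies in more than $q_j$ facets. By
lemma \ref{stable}, at least $q_j-2cjq_{j-1}=J^2E_j$ of them are witnesses.

Suppose that a facet $K$ is a witness of more than $E_j$ such sets. Some of them
form a sunflower with more than $4c(q_{j-1}+m)/\lambda_j$ members. Its kernel
$\kappa$ may be empty. Since $G_\kappa\not\subset K$, lemma \ref{avoid} gives a
nonempty face $Y\subseteq G_\kappa$ that misses $K$ and has codimension at most
$q_{j-1}+m$ in $G$. (For this step, and hence for the lemma, we assume that $G$
has no pyramid face of dimension greater than $m$.) For every petal $\pi$ we have
$Y\cap G_\pi\subset Y\cap K=\varnothing$. The petals are free by lemma
\ref{free}, and this again contradicts lemma \ref{stable}.

By double counting, there are at most $N(G)/J^2$ critical sets of each size with
nonempty intersection. Together they contain fewer than $N(G)$ facets. $\Box$

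\begin{theorem}
\label{cayley}
For every $m$, each polytope of sufficiently high dimension has a Cayley face
of dimension greater than $m$.
\end{theorem}

\proof Suppose not. By theorem \ref{few} and (9), there are stable faces $G$ of
arbitrarily large dimension $d$ that have no Cayley face of dimension greater
than $m$. In particular they have no such pyramid face, so lemma \ref{critical}
applies. Take the facet $H$ from that lemma. Let $Y_1,\dots,Y_b$ be the faces
$G_{\tau\setminus\{H\}}$, where $\tau$ runs over the critical sets containing
$H$. They are disjoint from $H$, and $b$ is bounded in terms of $m$.

Consider the faces $G_\sigma$ for all good sets $\sigma$ containing $H$. There
are at most $(N(G)+1)^m$ of them. By lemma \ref{stable}, each contains at least
the fraction $e^{-cq_J}$ of the vertices of $H$. Choosing vertices of $H$
greedily, we get a set $A$ that meets all these faces, with
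$$|A|\leq1+me^{cq_J}\log(N(G)+1).$$

A face of codimension at most $m$ has the form $G_\sigma$ with $|\sigma|\leq m$.
The set $\sigma$ is good, since all $q_j\geq m$. If $\sigma\cup\{H\}$ is good,
then $G_\sigma$ meets $A$. Otherwise $\sigma\cup\{H\}$ contains a critical set.
This set contains $H$, and so $G_\sigma$ lies in some $Y_i$. By lemma \ref{key}
we have $d<|A|+m(b+1)$. By (9), the right side grows at most logarithmically in
$d$. This is a contradiction. $\Box$

\section{Cubes and simplices}

We label the nonempty faces of $[0,1]^r$ by words $w\in\{0,1,*\}^r$. The
dimension of $w$ is the number of stars. An $r$-polytope $G$ is called a
{\em weak $r$-cube} if there is an inclusion-preserving map $w\mapsto G(w)$ to
the nonempty faces of $G$ with the following properties:
\begin{itemize}
\item $\dim G(w)\leq\dim w$ for all $w$,
\item every nonempty face $E$ of $G$ equals $G(w)$ for some $w$ with
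$\dim w=\dim E$.
\end{itemize}

\begin{proposition}
\label{weak}
For every $r$, each polytope of sufficiently high dimension has a face that is
a weak $r$-cube.
\end{proposition}

\proof We use induction on $r$. A vertex is a weak 0-cube. For $r>0$, take a
Cayley face of large dimension from theorem \ref{cayley}. Let its vertices lie
in the disjoint faces $H^0$ and $H^1$. Cut it by a hyperplane strictly
separating $H^0$ from $H^1$. The nonempty faces of the section correspond
bijectively to the faces that meet both $H^0$ and $H^1$, and the correspondence
raises the dimension by one.

By induction, the section has a face $S$ that is a weak $(r-1)$-cube. Let
$G(*w)$ be the face corresponding to $S(w)$. For $\eps=0,1$ put
$G(\eps w)=G(*w)\cap H^\eps$. This is a nonempty proper face of $G(*w)$, so the
first property holds. Put $G=G(*\cdots*)$.

The second property is clear for faces meeting both $H^0$ and $H^1$. Let $E$ be
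a nonempty face of $G$ lying in $H^\eps$. Then $E$ is a facet of some face $E'$
of $G$ that does not lie in $H^\eps$. We have $E'=G(*w)$ with $\dim w=\dim E$,
and $E=G(\eps w)$. $\Box$

\begin{proposition}
\label{cube}
For all $p$ and $k$ there is $r$ with the following property. If a weak
$r$-cube $G$ has no pyramid face of dimension greater than $p$, then it has a
$k$-cube as a face.
\end{proposition}

\proof Let $H_i^\eps$ be the image of the facet $\{x_i=\eps\}$ of $[0,1]^r$. The
faces $H_i^0$ and $H_i^1$ are proper, and together they contain all vertices of
$G$. Every facet of $G$ is one of the $H_i^\eps$. So at least $r/2$ indices $i$
have $H_i^0$ or $H_i^1$ equal to a facet.

Take such an index, and let $H$ be this facet. The face $T_i=H_i^0\cap H_i^1$ is
a proper face of $H$. By lemma \ref{avoid}, it is disjoint from a nonempty face
$E$ of $H$ of codimension at most $p$ in $H$. Let $G_i\not\subset H$ be a face of
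$G$ having $E$ as a facet. Then $G_i$ misses $T_i$ and lies in neither $H_i^0$
nor $H_i^1$. So $G_i=G(w^i)$, where $w^i$ has a star in place $i$ and at most
$p$ letters other than stars.

Let $\sigma_i$ be the set consisting of $(i,*)$ and the pairs $(h,w^i_h)$ with
$w^i_h\ne*$. These sets are distinct and have at most $p+1$ elements. If $r$ is
large, then $(2p+3)k$ of them form a sunflower. Say that two sets {\em conflict}
if they assign different letters to the same place. The kernel causes no
conflicts, and the petals are disjoint. So each member conflicts with at most
$2(p+1)$ others, and we can choose $k$ members $\sigma_i$, $i\in I$, without
conflicts. Take a word $w$ that agrees with all of them and has stars exactly in
the places of $I$. Then $G(w)\subseteq G_i$ for $i\in I$, so $G(w)$ misses all
these $T_i$.

Let $w'$ be a face of $w$, and let $i\in I$. Then $G(w')\subseteq H_i^\eps$ if and
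only if $w'_i=\eps$. Hence $w'\mapsto G(w')$ embeds the poset of nonempty faces
of a $k$-cube in that of $G(w)$. Since $\dim G(w)\leq k$, the embedding preserves
dimensions. So the flags in its image form a set closed under flips. Any two
flags of a polytope are connected by flips. Therefore the embedding is onto, and
$G(w)$ is a $k$-cube. $\Box$

\begin{theorem}
\label{main}
For all positive integers $\ell$ and $k$ there is an integer $f(\ell,k)$ such
that every convex polytope of dimension at least $f(\ell,k)$ has a face that is
an $\ell$-simplex or a $k$-cube.
\end{theorem}

\proof We use induction on $\ell$. Clearly $f(1,k)=1$. Let $\ell>1$ and
$p=f(\ell-1,k)$. Suppose that a polytope has a pyramid face of dimension greater
than $p$. The base of this pyramid has a $k$-cube or an $(\ell-1)$-simplex as a
face. In the second case the simplex and the apex span an $\ell$-simplex face.

If there is no such pyramid and the dimension is large enough, then
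propositions \ref{weak} and \ref{cube} give a $k$-cube. $\Box$

\begin{thebibliography}{99}

\bibitem{BBFK} G. Barthel, J.-P. Brasselet, K.-H. Fieseler, L. Kaup,
{\em Combinatorial intersection cohomology for fans}, Tohoku Math. J. 54
(2002), 1--41.

\bibitem{BBC} K. Bezdek, T. Bisztriczky, R. Connelly, {\em On hyperplanes and
polytopes}, Monatsh. Math. 109 (1990), 39--48.

\bibitem{BB} G. Blind, R. Blind, {\em Convex polytopes without triangular
faces}, Israel J. Math. 71 (1990), 129--134.

\bibitem{BL} P. Bressler, V. Lunts, {\em Intersection cohomology on nonrational
polytopes}, Compositio Math. 135 (2003), 245--278.

\bibitem{DFGLZ} J. A. De Loera, E. X. Fang, S. Guo, J. Lu, H. Zheng, {\em On
unavoidable faces of high-dimensional polytopes}, arXiv:2609.00397 (2026).

\bibitem{ER} P. Erd\H os, R. Rado, {\em Intersection theorems for systems of
sets}, J. London Math. Soc. 35 (1960), 85--90.

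\bibitem{FS} W. Fulton, B. Sturmfels, {\em Intersection theory on toric
varieties}, Topology 36 (1997), 335--353.

\bibitem{Kalai} G. Kalai, {\em On low-dimensional faces that high-dimensional
polytopes must have}, Combinatorica 10 (1990), 271--280.

\bibitem{Karu} K. Karu, {\em Hard Lefschetz theorem for nonrational polytopes},
Invent. Math. 157 (2004), 419--447.

\bibitem{Kh} A. G. Khovanskii, {\em Hyperplane sections of polyhedra, toric
varieties and discrete groups in Lobachevskii space}, Funct. Anal. Appl. 20
(1986), 41--50.

\bibitem{MKK} G. Meisinger, P. Kleinschmidt, G. Kalai, {\em Three theorems, with
computer-aided proofs, on three-dimensional faces and quotients of polytopes},
Discrete Comput. Geom. 24 (2000), 413--420.

\bibitem{Nik} V. V. Nikulin, {\em On the classification of arithmetic groups
generated by reflections in Lobachevskii spaces}, Izv. Akad. Nauk SSSR Ser. Mat.
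45 (1981), 113--142.

\bibitem{NP} B. Nill, A. Padrol, {\em The degree of point configurations: Ehrhart
theory, Tverberg points and almost neighborly polytopes}, European J. Combin. 50
(2015), 159--179.

\bibitem{PS} M. A. Perles, G. C. Shephard, {\em Facets and nonfacets of convex
polytopes}, Acta Math. 119 (1967), 113--145.

\bibitem{Raz} A. A. Razborov, {\em Lower bounds on the monotone complexity of
some Boolean functions}, Dokl. Akad. Nauk SSSR 281 (1985), 798--801.

\end{thebibliography}

\end{document}
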